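# Sharp non-uniqueness in law for SDEs with time-independent divergence-free drift

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct time-independent, periodic, divergence-free drifts on $\mathbb R^d$, $d\ge2$, for which $dX=b(X)dt+\sqrt2\,dW$ is solved by a continuum of strong Markov diffusions. Their laws differ from every starting point and on every time interval. All of them are limits of the mollified equation, have bounded transition densities, and satisfy Krylov and energy estimates. Their effective diffusivities fill any prescribed compact subinterval of $(1,\infty)$.

One such drift has arbitrarily small norm in the critical space $C^{-1}=B^{-1}_{\infty,\infty}$, even after any logarithmic correction $w$ with $\sum w_j^{-2}=\infty$. Another lies in $L^p$ for every $p<2$. Both thresholds are sharp. As a consequence, approximation solutions of Zhikov's problem are not unique, already in the plane.

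## 1. Introduction

Consider, in $\mathbb R^d$ with $d\ge2$,
$$dX_t=b(X_t)\,dt+\sqrt2\,dW_t,\qquad \operatorname{div}b=0,\qquad X_0\sim\mu. \tag{1.1}$$
A *mollifier* is a probability density $\phi\in C_c^\infty(\mathbb R^d)$. Put $\phi_N=N^d\phi(N\cdot)$ and $b_N=b*\phi_N$. As in [HZ, CHZ], a *weak solution* is a continuous adapted process $X$, together with a Brownian motion $W$ for the same filtration, such that
$$X_t=X_0+\lim_{N\to\infty}\int_0^tb_N(X_s)\,ds+\sqrt2\,W_t,$$
with the limit taken in $L^2$.

Let $\Delta_j$, $j\ge 0$, be the Littlewood–Paley blocks. A *weight* is a positive sequence $w$ with $w_{j+1}/w_j$ bounded above and away from zero. Set
$$\|b\|_{C^{-1}_w}=\sup_{j\ge0}w_j2^{-j}\|\Delta_jb\|_\infty .$$
The choice $w\equiv1$ gives the scaling-critical space $C^{-1}$.

### 1.1 Known results

**Critical drifts.** Chen, Hao and Zhang [CHZ] prove weak well-posedness, in a Krylov class and for every $\mu$, when $b\in L^\infty_tC_w^{-1}$. Their weights $w_j\approx j\log j\,\log\log j\cdots$ satisfy $\sum 1/w_j<\infty$.

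For $b\in L^\infty_t\mathrm{BMO}^{-1}$ there is a canonical diffusion with Gaussian bounds. This is due to Qian and Xi [QX], following [O, SSSZ]; see also [KV, FZ]. Up to a smooth bounded term, this class contains $C^{-1}_w$ whenever $\sum w_j^{-2}<\infty$.

**Supercritical drifts.** Hao and Zhang [HZ] construct weak solutions as subsequential limits of the mollified equation. They assume that $\mu$ has an $L^2$ density and that $b\in L^q_tH^\alpha_p$, with $\alpha\in[-1,0]$, $p,q\ge2$ and $2/q+d/p<2+\alpha$. They remove the subsequence under further assumptions, such as $b\in L^\infty_tB^{-1}_{\infty,2}+L^2_{t,x}$, and leave uniqueness open in general.

Gräfner and Perkowski [GP] prove uniqueness of *energy solutions* for $b\in L^p_tB^{-\gamma}_{p,1}$ with $p>2$ and $p\ge2/(1-\gamma)$.

**Zhikov's problem.** This is the stationary equation $-\operatorname{div}(\nabla u+A\nabla u)=g$, $u\in H^1_0$, with $A\in L^2$ skew-symmetric. Limits of solutions for bounded $A_n\to A$ are called *approximation solutions*. Solutions are unique if the drift $\operatorname{div}A$ is in $L^2$ (Zhikov [Zhi]) or if $e^{c|A|}\in L^1$ for some $c>0$ (Surnachev [Su]). In dimension three, Zhikov found a solution that is not an approximation solution. See [CO] for convex integration examples in higher dimensions.

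**Other counterexamples.** Weak uniqueness can fail at a singular starting point of a supercritical drift [Zha]. For time-dependent supercritical drifts, Lü and Röckner [LR] obtain non-uniqueness from finitely many prescribed initial laws by convex integration.

Closest to Theorem 3 below, Moerschell and Sorella [MS] construct, for each $p<2$, a time-dependent drift in $L^\infty_tL^p(\mathbb T^2)$ with non-unique bounded parabolic solutions of the advection–diffusion equation; see also [CL]. The examples in [HR, LZ] concern strong solvability rather than uniqueness in law.

To my knowledge, two basic questions have remained open:

1. Is (1.1) well posed in $C^{-1}$? If not, what is the exact logarithmic threshold?
2. For a time-independent drift in the regime where solutions exist, is a unique law selected by mollification, by the energy estimate, or by the Feller property?

We answer both.

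### 1.2 Results

Our drifts have the form
$$b=(-\partial_2\psi,\ \partial_1\psi,\ 0,\dots,0),\qquad \psi=\psi(x_1,x_2)\in\bigcap_{r<\infty}L^r(\mathbb T^2), \tag{1.2}$$
where $\mathbb T=\mathbb R/\mathbb Z$. All $L^r$ norms are taken over a period cell.

Fix a mollifier. A family of path laws $(\mathbb P_x)_{x\in\mathbb R^d}$ is a **limit diffusion** if there is one sequence $N_k\to\infty$ such that, for every $\mu$, the solution of (1.1) with drift $b_{N_k}$ converges in law to $\mathbb P_\mu=\int\mathbb P_x\,\mu(dx)$. Limit diffusions are very well-behaved solutions.

**Proposition 1.** *Let $b$ be as in (1.2). Every sequence $N\to\infty$ has a subsequence that defines a limit diffusion. Limit diffusions have the following properties.*

**(a)** *They are strong Markov. The projection to $\mathbb T^d$ is Feller, preserves Lebesgue measure, and has transition densities with $0<c(t)\le p_t\le C(1+t^{-d/2})$.*

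**(b)** *For every $\mu$, $\mathbb P_\mu$ is the law of a weak solution of (1.1), with respect to every mollifier. Itô's formula holds for smooth periodic functions, with the drift term again defined by mollification. If $b\in L^p$ for some $p>1$, the drift term in (1.1) is the absolutely convergent integral $\int_0^tb(X_s)ds$.*

**(c)** *(Krylov estimate.) For $d<r<\infty$, $m<\infty$, $0\le t-s\le1$, every $\mu$ and every smooth periodic vector field $F$,*
$$\Big\|\int_s^t\operatorname{div}F(X_\tau)\,d\tau\Big\|_{L^m(\mathbb P_\mu)}\le C_{d,m,r}\,(t-s)^{\frac12-\frac d{2r}}\|F\|_r. \tag{1.3}$$

**(d)** *(Energy estimate.) If the projection of $\mu$ to $\mathbb T^d$ has density at most $M$, then so does that of $X_t$, and for smooth periodic $f$,*
$$\mathbb E_\mu\sup_{t\le T}\Big|\int_0^tf(s,X_s)ds\Big|^2\le C_TM\int_0^T\|f(s)\|_{H^{-1}}^2ds. \tag{1.4}$$

**(e)** *The effective diffusivity $\mathcal D=\lim_{t\to\infty}\frac1{2t}\mathbb E_\mu|(X_t-X_0)\cdot e_2|^2$ exists, lies in $[1,\infty)$, and does not depend on $\mu$.*

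**(f)** *If two limit diffusions have the same law on $[0,T]$ for one $\mu$ and one $T>0$, they coincide.*

For bounded initial densities, (b) and (d) are the properties required of energy solutions in [GP].

Let $I\subset(1,\infty)$ be a nondegenerate compact interval. Call a drift of the form (1.2) **$I$-indeterminate** if, for every mollifier and every $\mathcal D\in I$, there is a limit diffusion with effective diffusivity $\mathcal D$. For such a drift, Proposition 1 gives a continuum of weak solutions with distinct laws, from every initial law and on every time interval $[0,T]$, all satisfying (a)–(d).

**Theorem 2 (critical drifts).** *Let $d\ge2$ and let $w$ be a weight with $\sum_jw_j^{-2}=\infty$. For every $I$ and every $\varepsilon>0$ there is an $I$-indeterminate drift with $\|b\|_{C^{-1}_w}\le\varepsilon$.*

*There is also a time-independent divergence-free drift with $\|b\|_{C_w^{-1}}\le\varepsilon$ for which (1.1) has no weak solution, for any initial law.*

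In particular, both existence and uniqueness fail in $C^{-1}$. Taking $w_j=\sqrt{1+j}$, they fail in $\bigcap_{q>2}B^{-1}_{\infty,q}$. Together with the positive results above, this identifies $\sum w_j^{-2}<\infty$ as the exact threshold.

**Theorem 3 (drifts just below $L^2$).** *Let $d\ge2$. For every $I$ there is an $I$-indeterminate drift such that:*

- *$b\in L^p$ for all $p<2$, and $b\in B^{-\gamma}_{p,1}(\mathbb T^d)$ whenever $0<\gamma\le1$ and $2\le p<2/(1-\gamma)$;*
- *$\psi$ is smooth outside a compact subset of $\mathbb T^2$ of Hausdorff dimension zero;*
- *$\exp(|\psi|^\beta)\in L^1(\mathbb T^2)$ for all $\beta<1$.*

Thus a single time-independent drift shows that the Gräfner–Perkowski line $p=2/(1-\gamma)$ is sharp, for every $\gamma\in(0,1]$ and in every dimension.

**Corollary 4.** *Let $d=2$ and let $b$ be $I$-indeterminate. Interpret $b\cdot\nabla u$ as $\partial_1(\psi\partial_2u)-\partial_2(\psi\partial_1u)$.*

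1. *For some smooth initial datum, $\partial_t\rho=\Delta\rho+b\cdot\nabla\rho$ has two distinct bounded continuous solutions on $[0,\infty)\times\mathbb T^2$ with $\nabla\rho\in L^2_{t,x}$. Both are limits of the mollified equation.*
2. *Let $\Omega\supset[-1,1]^2$ be a bounded domain. For some $g\in C_c^\infty(\Omega)$, the problem $-\Delta u-b\cdot\nabla u=g$, $u\in H_0^1(\Omega)$, has two distinct approximation solutions.*

After rescaling $\psi$, part 2 applies to any bounded planar domain. By Theorem 3, the exponents in the uniqueness theorems of Zhikov and of Surnachev are therefore both optimal, even for approximation solutions.

### 1.3 The mechanism

A fine shear flow with stream amplitude $a$ increases the diffusivity along the flow by about $a^2/\kappa_\perp$, where $\kappa_\perp$ is the diffusivity across it. This is Taylor dispersion. Now place a much finer and stronger perpendicular shear on its support. This increases $\kappa_\perp$ and switches the first shear off. A third shear switches off the second, and so switches the first back on. Heuristically,
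$$\mathcal D\approx1+\cfrac{a_1^2}{1+\cfrac{a_2^2}{1+\cdots}}.$$
If $a_n$ grows fast, the even and odd convergents have different limits. Each shear only has to cover the support of the previous one. The supports can therefore shrink, and the stream function can converge in every $L^r$.

Alternating shears and a parity-sensitive recursion of this kind appear in the work of Armstrong and Vicol [AV] on vanishing diffusivity. The shrinking supports are in the spirit of staircase laminates [AFS]. Our proofs do not use the heuristic. They construct test functions for two bounds of the variational type introduced in [AM, FP].

## 2. Limit diffusions

Write $L=\Delta+b\cdot\nabla$ and $\xi\wedge\eta=\xi_1\eta_2-\xi_2\eta_1$.

**Lemma 5.** *Let $b$ be any smooth periodic divergence-free field, and let $p_t$ be the transition density on $\mathbb T^d$. With constants independent of $b$,*
$$|p_t-1|\le Ct^{-d/2}e^{-t},\qquad p_t\ge c(t)>0, \tag{2.1}$$
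*and (1.3) and (1.4) hold.*

*Proof.* **Heat kernel.** The first bound is Nash's estimate [N] combined with the Poincaré inequality. Its proof uses only $L^1$-contractivity and the $L^2$ energy identity for $L$ and $L^*=\Delta-b\cdot\nabla$, in which $b$ does not appear.

For the lower bound we also follow Nash. Let $Y(s)=-\log2-\int\log p_s(x,y)\,dy$. Then
$$Y'=-\int|\nabla_y\log p_s|^2\le-\operatorname{Var}(\log p_s),$$
where the variance is taken with respect to $dy$. For $s\ge t/2$ we have $p_s\le M=M(t)$, so $|\{p_s\ge\frac12\}|\ge1/(2M)$. Hence $Y'\le-Y_+^2/(2M)$, which gives $Y(t)\le4M/t$. The same holds for the adjoint kernel. By Jensen's inequality,
$$\log p_{2t}(x,z)\ge\int\big(\log p_t(x,y)+\log p_t(y,z)\big)dy\ge-C(t).$$

**Krylov estimate.** Let $q=r/(r-1)\in(1,2)$, $\alpha=\frac12-\frac d{2r}$ and $p_s=p_s(x,\cdot)$. We have
$$\frac d{ds}\int p_s^q=-q(q-1)\int p_s^{q-2}|\nabla p_s|^2,\qquad \|\nabla p_s\|_q^2\le\|p_s\|_q^{2-q}\int p_s^{q-2}|\nabla p_s|^2,$$
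the second by Hölder's inequality. Therefore $\frac d{ds}\|p_s\|_q^2\le-2(q-1)\|\nabla p_s\|_q^2$. For $s\le1$ we have $\|p_s\|_q\le Cs^{-d/(2r)}$, and so $\int_s^{2s}\|\nabla p_\tau\|_q\,d\tau\le Cs^\alpha$. Sum over dyadic intervals. For $t\le1$ and time-dependent fields $H$ this gives the first of the bounds
$$\Big|\mathbb E_x\int_0^t\operatorname{div}H(s,X_s)ds\Big|\le Ct^\alpha\sup_s\|H(s)\|_r,\qquad \mathbb E_x\int_0^t|F|^2(X_s)ds\le Ct^{2\alpha}\|F\|_r^2. \tag{2.2}$$
The second follows directly from (2.1).

Put $a=t^\alpha\|F\|_r$ and solve $(\partial_s+L)u=-\operatorname{div}F$ with $u(t)=0$. By (2.2), $\|u\|_\infty\le Ca$. Moreover,
$$(\partial_s+L)u^2=2|\nabla u|^2+2F\cdot\nabla u-2\operatorname{div}(uF)\ge|\nabla u|^2-|F|^2-2\operatorname{div}(uF).$$
Itô's formula, (2.2) and the Markov property give
$$\mathbb E\Big[\int_s^t|\nabla u|^2(\tau,X_\tau)d\tau\,\Big|\,\mathcal F_s\Big]\le Ca^2\qquad(0\le s\le t).$$
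By Khasminskii's lemma, $\mathbb E(\int_0^t|\nabla u|^2)^k\le k!\,(Ca^2)^k$. Since
$$\int_0^t\operatorname{div}F(X_s)ds=u(0,X_0)+\sqrt2\int_0^t\nabla u\cdot dW,$$
the Burkholder–Davis–Gundy inequality and the Markov property prove (1.3).

**Energy estimate.** This is the usual forward–backward martingale argument, as in [GP]. It suffices to treat the stationary process, whose time reversal has generator $L^*$. Write $f=g-\Delta g$, and add Itô's formulas for $g$ along the process and along its reversal. This expresses $2\int_0^t\Delta g(s,X_s)ds$ through a forward and a backward martingale, each with bracket $2\int|\nabla g|^2$. Doob's inequality gives (1.4). ∎

### The cell problem

For $\psi\in L^\infty(\mathbb T^2)$, the Lax–Milgram lemma gives a unique mean-zero $\chi\in H^1(\mathbb T^2)$ such that $\theta=x_2+\chi$ satisfies
$$\int\nabla\theta\cdot\nabla\varphi=\int\psi\,\nabla\theta\wedge\nabla\varphi\qquad\text{for all }\varphi\in H^1(\mathbb T^2). \tag{2.3}$$
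This is the weak form of $L\theta=0$. Define
$$D(\psi)=\|\nabla\theta\|_2^2=1+\|\nabla\chi\|_2^2.$$
Taking $\varphi=\chi$ shows that $\|\nabla\chi\|_2\le\|\psi\|_2$.

If $\psi$ is smooth, $\theta(X_t)-\theta(X_0)$ is a martingale with bracket $2\int|\nabla\theta|^2$. For $t\ge1$, (2.1) gives
$$\mathbb E|\theta(X_t)-\theta(X_1)|^2=2D(\psi)(t+O(1)),\qquad \mathbb E\,\chi(X_t)^2\le C\|\psi\|_2^2.$$
Each component of $b$ is the divergence of a field of modulus at most $|\psi|$. Using (1.3) with $r=2d$ on $[0,1]$, we obtain
$$\Big|\,\|(X_t-X_0)\cdot e_2\|_{L^2(\mathbb P_\mu)}-\sqrt{2D(\psi)t}\,\Big|\le C(1+\|\psi\|_{2d}),\qquad t\ge1. \tag{2.4}$$

### Proof of Proposition 1

A mollifier on $\mathbb R^d$ acts on $\psi$ through its two-dimensional marginal, which is again a mollifier. Let $\psi^N=\psi*\phi_N$, with generator $L_N$ and diffusion $X^N$. Then $\psi^N\to\psi$ in every $L^r$, $r<\infty$. By (1.3), uniformly in $N$ and $\mu$,
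$$\|X^N_t-X^N_s\|_{L^m}\le C_m|t-s|^{1/4}\qquad(|t-s|\le1). \tag{2.5}$$
In particular, the laws of $X^N$ are tight for each $\mu$.

**Compactness of resolvents.** First let $d=2$. We use the planar continuity argument of [SSSZ]. Fix a smooth periodic $f$ and $\lambda\ge1$, and let $u=(\lambda-L_N)^{-1}f$. Then $\|\nabla u\|_2\le\|f\|_\infty$ and $|L_Nu|\le2\|f\|_\infty$. For small $\rho$ and any $x$,
$$\int_\rho^{\sqrt\rho}\big(\operatorname{osc}_{\partial B(x,R)}u\big)^2\frac{dR}R\le2\pi\|\nabla u\|_2^2.$$
So for some $R\in[\rho,\sqrt\rho]$, the oscillation on $\partial B(x,R)$ is at most $C\|f\|_\infty|\log\rho|^{-1/2}$.

Let $\tau$ be the exit time from $B(x,R)$. By (2.1), $\mathbb P_y(\tau>R)\le CR\le\frac12$ for all $y$, and hence $\mathbb E_y\tau\le2R$. Dynkin's formula now gives
$$\operatorname{osc}_{B(x,\rho)}u\le C\|f\|_\infty\big(|\log\rho|^{-1/2}+\sqrt\rho\big).$$

By Arzelà–Ascoli and a diagonal argument, along a subsequence $(\lambda-L_N)^{-1}\to R_\lambda$ strongly on $C(\mathbb T^2)$ for all $\lambda\in\mathbb N$. The $R_\lambda$ satisfy the resolvent identity, so they have a common range. By (2.5),
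$$\|\lambda R_\lambda f-f\|_\infty\le C\lambda^{-1/4}\|\nabla f\|_\infty,$$
so this range is dense. By the Trotter–Kato theorem [EN, III.4.9], the semigroups converge strongly, locally uniformly in time, to a Feller semigroup $P_t$.

For $d>2$ the other coordinates are independent Brownian motions, so the same conclusion holds on $C(\mathbb T^d)$.

**Parts (a), (c), (d), (e).** A continuous path in $\mathbb R^d$ is determined by its starting point and its projection to $\mathbb T^d$. So tightness and convergence of the semigroups give convergence in law for every $\mu$. Thus the subsequence defines a limit diffusion, and every limit diffusion arises in this way. The bounds of Lemma 5 pass to the limit, which gives (a), (c) and (d).

By (2.5), second moments converge, so (2.4) passes to the limit along any further subsequence on which the bounded sequence $D(\psi^N)$ converges. This proves (e), with
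$$\mathcal D=\lim_{k\to\infty}D(\psi^{N_k}). \tag{2.6}$$

**Part (b).** Take a joint limit $(X,W)$ of $(X^{N_k},W)$. Independence of the future increments of $W$ from the joint past survives the limit, so $W$ is a Brownian motion for the joint filtration. For smooth $f$ with periodic gradient, set
$$A^f_t=f(X_t)-f(X_0)-\int_0^t\Delta f(X_s)ds-\sqrt2\int_0^t\nabla f(X_s)\cdot dW_s.$$
The same expression for $X^N$ equals $\int_0^tb_N\cdot\nabla f(X^N_s)ds$. It converges jointly in law to $A^f_t$, because by (2.5) the stochastic integrals are uniformly approximated by Riemann sums.

Let $\tilde\psi$ be any smooth periodic stream function, with drift $\tilde b$. Then
$$(b_N-\tilde b)\cdot\nabla f=\operatorname{div}\big((\psi^N-\tilde\psi)(\partial_2f,-\partial_1f,0,\dots,0)\big).$$
By (1.3) and Fatou's lemma,
$$\Big\|A^f_t-\int_0^t\tilde b\cdot\nabla f(X_s)ds\Big\|_{L^m}\le C_{t,f,m}\|\psi-\tilde\psi\|_{2d}.$$
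Letting $\tilde\psi$ run through any mollification of $\psi$ proves Itô's formula. The choices $f=x_i$ give (1.1). Finally, the planar bound (2.1) gives $\mathbb E\int_0^t|h|(X_s)ds\le C_t\|h\|_p$ for periodic $h=h(x_1,x_2)$ and $p>1$. Applying this to $b$ and to $b-b_N$ proves the last claim of (b).

**Part (f).** Let $P_t,P'_t$ be the two semigroups. By the Markov property, $P_tf(X_{T/2})=P'_tf(X_{T/2})$ almost surely, for $t\le T/2$ and $f\in C(\mathbb T^d)$. The projected law of $X_{T/2}$ has full support by (a), and both functions are continuous. So $P_t=P'_t$ for $t\le T/2$, and hence for all $t$. ∎

## 3. A criterion for indeterminacy

Sections 3–5 take place in the plane. For $H^1_{\rm loc}$ functions $f,g$ with periodic gradients, integration by parts gives
$$\int\nabla f\wedge\nabla g=\Big(\int\nabla f\Big)\wedge\Big(\int\nabla g\Big). \tag{3.1}$$

**Lemma 6.** *Let $\psi,\psi'\in L^\infty(\mathbb T^2)$. Let $u,v$ be Lipschitz with periodic gradients, and put $E=\psi\nabla u-\nabla v$.*

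1. *If $u-x_2$ is periodic, then $\sqrt{D(\psi)-1}\le2\|\nabla u-e_2\|_2+\|E\|_2$.*
2. *If $u$ is periodic, then $|\int\partial_1v|\le\sqrt{D(\psi)}\,(\|\nabla u\|_2+\|E\|_2)$.*
3. *$|\sqrt{D(\psi)}-\sqrt{D(\psi')}|\le\|\psi-\psi'\|_\infty\sqrt{D(\psi)}$.*

*Proof.* For 1, take $\varphi=\theta-u$ in (2.3). Since $\nabla\theta\wedge\nabla\varphi=\nabla u\wedge\nabla\varphi$, (3.1) gives
$$\|\nabla\varphi\|_2^2+\int(\nabla u-e_2)\cdot\nabla\varphi=\int E\wedge\nabla\varphi.$$
Thus $\|\nabla\varphi\|_2\le\|\nabla u-e_2\|_2+\|E\|_2$. Now use $\nabla\chi=\nabla\varphi+\nabla u-e_2$.

For 2, take $\varphi=u$. By (3.1),
$$\int\nabla\theta\cdot\nabla u=-\int\partial_1v+\int\nabla\theta\wedge E.$$

For 3, subtract the two cell problems and test with $\varphi=\theta-\theta'$. This gives $\|\nabla\varphi\|_2^2=\int(\psi-\psi')\nabla\theta\wedge\nabla\varphi$. ∎

From now on $\kappa\le1/10$ is the reciprocal of an integer, and $C$ denotes absolute constants. A **$\kappa$-ladder** for $\psi\in\bigcap_{r<\infty}L^r(\mathbb T^2)$ consists of functions $\psi_n\in L^\infty(\mathbb T^2)$, Lipschitz functions $u_n,v_n$ with periodic gradients, and integers $N_n\to\infty$, such that:

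- **(L1)** $\|\psi*\phi_{N_n}-\psi_n\|_\infty\to0$ for every mollifier $\phi$.
- **(L2)** $\|\psi_n\nabla u_n-\nabla v_n\|_2\le C\kappa^4$.
- **(L3)** For even $n$, $u_n-x_2$ is periodic and $\|\nabla u_n-e_2\|_2\le C\kappa$.
- **(L4)** For odd $n$, $u_n$ is periodic, $\|\nabla u_n\|_2\le C$ and $\int\partial_1v_n\ge\kappa^2$.

**Lemma 7.** *Given $I$, let $\kappa$ be small enough. If $\psi$ has a $\kappa$-ladder, then the drift with stream function $\kappa^{-3}\psi$ is $I$-indeterminate.*

*Proof.* Let $D_N=D(\kappa^{-3}\psi*\phi_N)$. This sequence is bounded. Apply Lemma 6 to the stream function $\kappa^{-3}\psi*\phi_{N_n}$ and the pair $(u_n,\kappa^{-3}v_n)$. By (L1) and (L2), $\|E\|_2\le C\kappa+o(1)$. Even and odd $n$ give, respectively,
$$\liminf_ND_N\le1+C\kappa^2,\qquad\limsup_ND_N\ge C^{-1}\kappa^{-2}.$$
Also,
$$\|\psi*(\phi_{N+1}-\phi_N)\|_\infty\le C_\phi\|\psi\|_4\|\phi_{N+1}-\phi_N\|_{L^{4/3}(\mathbb R^2)}=O(N^{-1/2}).$$
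By Lemma 6(3), $D_{N+1}-D_N\to0$. Hence every point of $[\liminf D_N,\limsup D_N]$ is a limit point of $(D_N)$. For small $\kappa$ this interval contains $I$. Proposition 1 and (2.6) finish the proof. ∎

It remains to build ladders. In both constructions, put $i(n)=1$ for odd $n$ and $i(n)=2$ for even $n$. Let $j(n)=3-i(n)$ be the other index.

## 4. Proof of Theorem 2

Write $\|f\|_w=\sup_kw_k\|\Delta_kf\|_\infty$. By Bernstein's inequality, $\|b\|_{C_w^{-1}}\le C\|\psi\|_w$. By Lemma 7, the first assertion of Theorem 2 follows if, for each $\kappa$, we find $\psi$ with a $\kappa$-ladder and
$$\|\psi\|_w\le\delta:=\kappa^4.$$

### 4.1 Profiles

Let $\tau>0$ and $J\in\mathbb N$. Since $\sum w_l^{-2}=\infty$, there is a finite sum
$$S(t)=\sum_{l\ge J}s_l\cos(2\pi2^lt),\qquad0\le s_l\le\tau/w_l,\qquad\sum s_l^2=2.$$
It has period $2^{-J}$, with $\int_0^1S=0$ and $\int_0^1S^2=1$. Its primitive $\Sigma(t)=\int_0^tS$ is periodic, and $|\Sigma|\le2^{-J}$. By the inequality for lacunary series [Zy, Ch. V, §8], $\|S\|_r\le C_r$ for all $r<\infty$, uniformly in $\tau$ and $J$.

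For $F\in C^\infty(\mathbb T^2)$ and every $m$,
$$\|\Delta_k(F\cos(2\pi2^lx_i))\|_\infty\le C_{F,m}2^{-m|k-l|}.$$
For $k\le l$, integrate by parts $m$ times against the cosine. For $k>l$, use $\|\Delta_kf\|_\infty\le C_m2^{-mk}\|\nabla^mf\|_\infty$. Since $w_k/w_l\le C_w^{|k-l|}$, choosing $m$ large gives
$$\|F(x)S(x_i)\|_w\le C_{F,w}\,\tau,\qquad\text{uniformly in }J. \tag{4.1}$$

### 4.2 The induction

Put
$$a_n=(n!)^2\kappa^{1-n},\qquad\nu_n=2^{1-n(n+1)/2}.$$
We construct $\psi_n=G_1+\dots+G_n$, where
$$G_n=a_nF_n(x)S_n(x_{i(n)}),\qquad|F_n|\le C2^{n/2},\qquad|\operatorname{supp}F_n|\le\nu_n.$$
Here $F_n$ is smooth and periodic, and $S_n$ is a profile as above. Whatever the later choices are, Hölder's inequality gives
$$\|G_n\|_r\le C_ra_n2^{n/2}\nu_n^{1/(2r)}. \tag{4.2}$$
This is summable in $n$ for each $r<\infty$. Fix in advance $B=B(\kappa)\ge1$ exceeding the sum of these bounds for $r=2$.

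The functions $u_n,v_n$ will be smooth. Write $E_n=\psi_n\nabla u_n-\nabla v_n$. Set $N_0=1$. Once $\psi_n$ is chosen, pick $N_n>N_{n-1}$ with $N_n\ge n\|\nabla\psi_n\|_\infty$.

For $n\ge1$ we require, for every mollifier $\phi$ and all $N\le N_{n-1}$,
$$\|G_n\|_w\le\delta2^{-n},\qquad\|G_n*\phi_N\|_\infty\le(1+\|\nabla\phi\|_{L^1})2^{-n},\qquad\|G_n\nabla u_{n-1}\|_2\le3a_n. \tag{4.3}$$
For $n\ge2$ we require that $u_n-u_{n-2}$ and $v_n-v_{n-2}$ are periodic, and that
$$\|\nabla(u_n-u_{n-2})\|_2\le\frac{4\kappa}{n^2},\qquad\|\partial_{j(n)}(u_n-u_{n-2})\|_\infty\le\frac{\delta}{B}2^{-n}, \tag{4.4}$$
$$\|E_n\|_2\le\|E_{n-2}\|_2+\frac\delta B\big(\|G_{n-1}\|_2+\|G_n\|_2\big)+\delta2^{-n}. \tag{4.5}$$

**Start.** Let $\psi_0=0$, $u_0=x_2$ and $v_0=0$. Let $F_1=1$ and
$$G_1=S(x_1),\qquad u_1=\Sigma(x_1),\qquad v_1=\int_0^{x_1}S^2.$$
Then $E_0=E_1=0$ and $\int\partial_1v_1=1$. For small $\tau$ and large $J$, (4.3) holds. With these starting values, (4.4) implies at every stage that
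$$\|\nabla u_n\|_2\le2,\qquad\|\partial_{j(n)}u_n\|_\infty\le\delta/B. \tag{4.6}$$

**Step $n\ge2$.** Write $i=i(n)$ and $j=j(n)$. Choose:

- $\xi\in C^\infty(\mathbb T^2;[0,1])$, equal to $1$ on $\operatorname{supp}F_{n-1}$, with $|\operatorname{supp}\xi|\le2\nu_{n-1}$;
- $\eta\in C^\infty(\mathbb T)$, supported in an interval of length $2^{-n-2}$, with $\int\eta^2=1$ and $|\eta|\le C2^{n/2}$.

Let $M$ be a power of two and put $F_n=\xi(x)\eta(Mx_i)$. For large $M$,
$$|\operatorname{supp}F_n|\le2\cdot2^{-n-2}\cdot2\nu_{n-1}=\nu_n.$$
Given $M$, use (4.1) to fix $\tau$ so that the first bound in (4.3) holds for all $J$. Take $2^J\ge M$ and let $S_n=S$ be the corresponding profile. Define
$$g(t)=\eta(Mt)S(t),\qquad c=-\frac{G_{n-1}\,\partial_iu_{n-2}}{a_n},\qquad u_n=u_{n-2}+c(x)\,\eta(Mx_i)\,\Sigma(x_i).$$
Thus $G_n=a_n\xi\,g(x_i)$. The function $c$ does not depend on $M$ or $J$. It satisfies $\xi c=c$ and, by (4.3), $\|c\|_2\le3a_{n-1}/a_n=3\kappa/n^2$.

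Below, $o(1)$ refers to the limit $J\to\infty$ followed by $M\to\infty$. Since $|\Sigma|\le2^{-J}$,
$$\nabla u_n=\nabla u_{n-2}+c\,g(x_i)\,e_i+o(1)\quad\text{uniformly}. \tag{4.7}$$
Averaging first $S^2$ and then $\eta(M\cdot)^2$ gives $\int f\,g(x_i)^2=\int f+o(1)$ for each fixed continuous $f$. With $f=c^2$ and (4.7), this yields (4.4). With $f=\xi^2|\nabla u_{n-1}|^2$, it yields the third bound in (4.3). The second bound in (4.3) holds for large $J$, because
$$G_n=a_n\big[\partial_i(F_n\Sigma)-\Sigma\,\partial_iF_n\big].$$

It remains to define $v_n$. By (4.7), the bound $\|\psi_n\|_2\le B$ and the choice of $c$, we have in $L^2$
$$\psi_n\nabla u_n-\psi_{n-2}\nabla u_{n-2}=(G_{n-1}+G_n)\,\partial_ju_{n-2}\,e_j+\big[f_1\gamma_1(x_i)+f_2\gamma_2(x_i)\big]e_i+o(1), \tag{4.8}$$
where
$$\gamma_1=g,\qquad\gamma_2=g^2-1,\qquad f_1=a_n\xi\,\partial_iu_{n-2}+\psi_{n-1}c,\qquad f_2=a_nc.$$
The $f_k$ are smooth, periodic and independent of $M$ and $J$. The $\gamma_k$ have period $1/M$, mean $o(1)$, and $L^1$ norm at most $2+o(1)$. So $\Gamma_k(t)=\int_0^t(\gamma_k-\int_0^1\gamma_k)$ is periodic and uniformly $o(1)$. Put
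$$v_n=v_{n-2}+f_1\Gamma_1(x_i)+f_2\Gamma_2(x_i).$$
Then $\nabla(v_n-v_{n-2})$ equals the $e_i$ term in (4.8), up to $o(1)$. Together with (4.6) this gives (4.5). Choosing $M$ large and then $J$ large completes the step.

### 4.3 Conclusion

By (4.2) and (4.3), $\psi=\sum G_n$ lies in every $L^r$, $r<\infty$, and $\|\psi\|_w\le\delta$. By the choice of $N_n$ and (4.3),
$$\|\psi*\phi_{N_n}-\psi_n\|_\infty\le C_\phi(n^{-1}+2^{-n}),$$
which is (L1). Summing (4.5) gives $\|E_n\|_2\le2\delta$, which is (L2). Summing (4.4) gives (L3) and (L4), with $\int\partial_1v_n=1$ for odd $n$. This proves the first assertion of Theorem 2.

### 4.4 Non-existence

Take the stream distribution
$$\psi(x_1)=\varepsilon'\sum_{l\ge1}\min(1,w_l^{-1})\cos(2\pi2^lx_1),$$
with $\varepsilon'>0$ so small that $b=(0,\psi'(x_1),0,\dots,0)$ has $\|b\|_{C_w^{-1}}\le\varepsilon$. Then $\psi\notin L^2$, so its mollifications satisfy $\|\psi^N\|_2\to\infty$. Their mean-zero primitives $\Gamma_N$ are uniformly bounded.

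Any weak solution has first coordinate $X^1=X^1_0+\sqrt2W^1$. By Itô's formula,
$$\int_0^t(\psi^N)'(X_s^1)ds=\Gamma_N(X^1_t)-\Gamma_N(X^1_0)-\sqrt2\int_0^t\psi^N(X^1_s)dW^1_s.$$
For $t>0$ the last term has variance at least $c_t\|\psi^N\|_2^2\to\infty$. So the drift term has no $L^2$ limit, and no weak solution exists. ∎

## 5. Proof of Theorem 3

We now carry two pairs $(u^a,v^a)$, $a=1,2$, at the same time. The relations $\psi\nabla u^a=\nabla v^a$ will both hold, up to small errors, except on a family of squares where they demand opposite values of $\psi$. At each step we move this conflict into much smaller squares and alternate the pair that is satisfied there. In the plane, shrinking a square by a factor $e^{-\Lambda}$ costs only a factor $C\Lambda$ in Dirichlet energy. This is what allows us to reach every $p<2$.

Put $\sigma_1=1$ and $\sigma_2=-1$. Let $B_*$ be the disc of radius $1/10$ centred at $(\frac12,\frac12)$.

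### 5.1 One tile

**Lemma 8.** *Let $\lambda>1$, $\Lambda\ge1$, $0<\epsilon<1/100$ and $i\in\{1,2\}$. There are $\Psi\in C^\infty(\mathbb T^2)$, Lipschitz functions $U^a,V^a$ for $a=1,2$, and two disjoint closed axis-parallel squares $S_\pm\subset(0,1)^2\setminus B_*$ of side $e^{-\Lambda}/10$, with the following properties.*

1. *The functions $U^a-y_a$ and $V^a-\sigma_ay_a$ are periodic and bounded by $C$ and $C\lambda$, respectively. Also $\|\nabla U^a\|_2^2\le C\Lambda$, $\|\nabla V^a\|_2^2\le C\lambda^2\Lambda$, and $\nabla U^a=0$ on $B_*$.*
2. *$|\Psi|\le\lambda$ and $|\nabla\Psi|\le C\lambda e^\Lambda/\epsilon$.*
3. *On $S_\pm$,*
$$\nabla U^a=s_\pm e_a,\qquad\nabla V^a=\pm\sigma_a\lambda s_\pm e_a,\qquad\Psi=\pm\sigma_i\lambda,$$
*where the constants $s_\pm>0$ satisfy $s_+^2|S_+|+s_-^2|S_-|=\frac12(1+\lambda^{-2})$.*
4. *$\displaystyle\int_{[0,1]^2\setminus(S_+\cup S_-)}|\Psi\nabla U^a-\nabla V^a|^2\le C\lambda^2\Lambda\epsilon$.*

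*Proof.* **Bands.** Let $J_+=[0.2,0.3]$, $J_-=[0.7,0.8]$ and $q_\pm=\frac12(1\pm\lambda^{-1})$. Let $U,V:\mathbb R\to\mathbb R$ vanish at $0$ and have the $1$-periodic derivatives
$$U'=10(q_+\mathbf 1_{J_+}+q_-\mathbf 1_{J_-}),\qquad V'=10\lambda(q_+\mathbf 1_{J_+}-q_-\mathbf 1_{J_-}).$$
Both derivatives have mean $1$. Put $U_0^a=U(y_a)$ and $V^a_0=\sigma_aV(y_a)$. Fix $\alpha\in C^\infty(\mathbb T;[-1,1])$ with $\alpha=\pm1$ on $J_\pm$. Then
$$\nabla V_0^a=\sigma_a\lambda\,\alpha(y_a)\nabla U_0^a.$$

Let $j=3-i$. Take $\eta\in C^\infty(\mathbb T;[0,1])$ equal to $1$ on $J_+\cup J_-$, supported in the $\epsilon$-neighbourhood of this set, with $|\eta'|\le C/\epsilon$. Define
$$\Psi_0=\lambda\big[\eta(y_i)\,\sigma_i\alpha(y_i)+(1-\eta(y_i))\,\sigma_j\alpha(y_j)\big].$$
Then $\Psi_0\nabla U_0^i=\nabla V_0^i$, and
$$\Psi_0\nabla U_0^j-\nabla V_0^j=\sigma_i\lambda\,\eta(y_i)\big(\alpha(y_i)+\alpha(y_j)\big)U'(y_j)\,e_j.$$
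This vanishes on $J_+\times J_-$ and on $J_-\times J_+$. Outside the two squares $J_\pm\times J_\pm$, it is therefore bounded by $C\lambda$ and supported in a set of area at most $C\epsilon$.

**Shrinking.** The squares $J_\pm\times J_\pm$ lie in the discs of radius $0.1$ around their centres $z_\pm$. Fix a smooth nonincreasing function $\gamma$ with $\gamma=1$ on $[0,0.1]$ and $\gamma=0$ on $[0.2,\infty)$. Define
$$\Theta(z+y)=z+e^{-\Lambda\gamma(|y|)}y\qquad(z\in z_\pm+\mathbb Z^2,\ |y|\le0.2),$$
and let $\Theta$ be the identity elsewhere, in particular on $B_*$. This is a smooth diffeomorphism that preserves each unit cell. The singular values of its differential are
$$e^{-\Lambda\gamma}\qquad\text{and}\qquad e^{-\Lambda\gamma}\big(1+\Lambda|y||\gamma'|\big).$$
So $\Phi=\Theta^{-1}$ satisfies $|D\Phi|\le e^\Lambda$ and $|D\Phi|^2\le C\Lambda\det D\Phi$. For any vector field $H$ and measurable set $A$, a change of variables gives
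$$\int_{\Theta(A)}|(D\Phi)^{\mathsf T}H\circ\Phi|^2\le C\Lambda\int_A|H|^2. \tag{5.1}$$

Set $\Psi=\Psi_0\circ\Phi$, $U^a=U^a_0\circ\Phi$, $V^a=V_0^a\circ\Phi$ and $S_\pm=\Theta(J_\pm\times J_\pm)$. Properties 1 and 4 follow from the construction and (5.1), and property 2 from the chain rule. On $S_\pm$ we have $D\Phi=e^\Lambda\mathrm{Id}$. So property 3 holds with $s_\pm=10e^\Lambda q_\pm$, for which $s_\pm^2|S_\pm|=q_\pm^2$. ∎

### 5.2 The induction

Set $m_n=(n+3)\log^4(n+3)$ for $n\ge0$, and $r_0=\kappa^2$. For $n\ge1$ set
$$\lambda_n=\frac{m_n}{m_{n-1}},\quad\Lambda_n=\log^2(n+3),\quad\epsilon_n=\frac{\kappa^8}{n^4},\quad k_n=\frac{n^8}{\kappa^8},\quad\rho_n=\frac{r_{n-1}}{k_n},\quad r_n=\frac{e^{-\Lambda_n}\rho_n}{10}.$$
Note that $k_n$ is an integer, $1<\lambda_n\le4$, and $\log\lambda_n=O(1/n)$.

At stage $n$ we have $\psi_n\in C^\infty(\mathbb T^2)$, Lipschitz functions $u_n^a,v_n^a$ with periodic gradients, and a finite family $\mathcal Q_n$ of closed squares in $\mathbb T^2$. The squares have side $r_n$, disjoint interiors and union $K_n$. Each $Q\in\mathcal Q_n$ carries numbers $s_Q>0$ and $h_Q=\pm m_n$ such that, on $Q$,
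$$\nabla u^a_n=s_Qe_a,\qquad\nabla v^a_n=\sigma_ah_Qs_Qe_a,\qquad\psi_n=\sigma_{i(n)}h_Q. \tag{5.2}$$
Write $E^a_n=\psi_n\nabla u^a_n-\nabla v_n^a$. By (5.2),
$$E_n^{i(n)}=0\quad\text{on }K_n. \tag{5.3}$$

**Start.** Let $\psi_0=-m_0$, $u_0^2=x_2$ and $v_0^2=-m_0x_2$. Let $u^1_0,v^1_0$ depend only on $x_1$, with periodic derivatives
$$\partial_1u_0^1=\mathbf 1_{[0,r_0]}-\mathbf 1_{[r_0,2r_0]},\qquad\partial_1v_0^1=m_0\mathbf 1_{[0,2r_0]}.$$
Divide $K_0=[0,r_0]\times[0,1]$ into $\kappa^{-2}$ squares, with $s_Q=1$ and $h_Q=m_0$. Then (5.2) holds, and $E_0^1=E^2_0=0$ outside $K_0$.

**Step $n\ge1$.** Nothing changes outside $K_{n-1}$. Apply Lemma 8 with parameters $\lambda_n,\Lambda_n,\epsilon_n,i(n)$, and write $j=j(n)=i(n-1)$.

Take $Q\in\mathcal Q_{n-1}$, with lower left corner $x_Q$ and numbers $s,h$. Use the coordinate $y=(x-x_Q)/\rho_n\in[0,k_n]^2$, which divides $Q$ into $k_n^2$ unit *tiles*. Choose $\zeta\in C_c^\infty((0,k_n)^2;[0,1])$ with $\zeta=1$ on $[1,k_n-1]^2$ and $|\nabla\zeta|\le C$. Let $\omega$ be a fixed smooth periodic function with integral $1$, supported in $B_*+\mathbb Z^2$. On each tile $T$ define
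$$\begin{aligned}
u^a_n&=u^a_{n-1}+s\rho_n\,\zeta(y)\big(U^a(y)-y_a\big),\\
v^a_n&=v^a_{n-1}+hs\rho_n\,\zeta(y)\big(V^a(y)-\sigma_ay_a\big),\\
\psi_n&=\psi_{n-1}+h\big[\zeta(y)(\Psi(y)-\sigma_j)-\beta_T\,\omega(y)\big],
\end{aligned}$$
where $\beta_T=\int_T\zeta(\Psi-\sigma_j)\,dy$. All three increments are compactly supported in the interior of $Q$. The increment $G_n=\psi_n-\psi_{n-1}$ is smooth and has mean zero on every tile.

Call a tile *inner* if it lies in $[1,k_n-1]^2$. On inner tiles,
$$\nabla u^a_n=s\nabla U^a(y),\qquad\nabla v^a_n=hs\nabla V^a(y),\qquad\psi_n=h(\Psi-\beta_T\omega)(y). \tag{5.4}$$
Let $\mathcal Q_n$ consist of the copies of $S_\pm$ in all inner tiles. By Lemma 8(3), they satisfy (5.2) with the numbers $ss_\pm$ and $\pm\lambda_nh$. This completes the step.

### 5.3 The ladder estimates

Let $\mathcal E_n=\sum_{Q\in\mathcal Q_n}s_Q^2|Q|$. Then $\mathcal E_0=\kappa^2$ and $\mathcal E_n\le\frac12(1+\lambda_n^{-2})\,\mathcal E_{n-1}$. Observe that
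$$\tfrac12(1+\lambda^{-2})=\lambda^{-1}\cosh(\log\lambda)\le\lambda^{-1}e^{(\log\lambda)^2/2}.$$
Since $\sum(\log\lambda_n)^2<\infty$, it follows that
$$\mathcal E_n\le C\kappa^2/m_n. \tag{5.5}$$

The function $\psi_{n-1}$ is constant on each square where it is modified. So Lemma 8(2) and induction give
$$|G_n|+|\psi_n|\le Cm_n,\qquad|\nabla G_n|+|\nabla\psi_n|\le\frac{Cm_n}{\epsilon_nr_n}. \tag{5.6}$$

**Energy.** By Lemma 8(1), $\int_{K_{n-1}}|\nabla u^a_n|^2\le C\Lambda_n\mathcal E_{n-1}$. Nothing changes on $K_{l-1}\setminus K_l$ after step $l$. Hence, for all $n$,
$$\int_{K_0}|\nabla u_n^a|^2\le C\kappa^2\Big(1+\sum_{l\ge1}\frac{\Lambda_l}{m_{l-1}}\Big)\le C\kappa^2. \tag{5.7}$$

**Errors.** On an inner tile, use (5.4), the identity $\omega\nabla U^a=0$, and Lemma 8(4). The integral of $|E_n^a|^2$ over the tile, outside the two new squares, is at most $Cm_n^2s^2\Lambda_n\epsilon_n\rho_n^2$.

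On any other tile the integral is at most $Cm_n^2s^2\Lambda_n\rho_n^2$, by Lemma 8(1) and (5.6). These tiles form a fraction at most $4/k_n\le4\epsilon_n$ of all tiles. Therefore
$$\int_{K_{n-1}\setminus K_n}|E_n^a|^2\le Cm_n^2\Lambda_n\epsilon_n\mathcal E_{n-1}\le Cm_n\Lambda_n\epsilon_n,\qquad a=1,2.$$
Summing over the generations and using (5.3),
$$\|E_n^{i(n)}\|_2^2\le C\kappa^8\sum_{l\ge1}m_l\Lambda_ll^{-4}\le C\kappa^8. \tag{5.8}$$

Put $(u_n,v_n)=(u_n^{i(n)},v_n^{i(n)})$. All modifications were periodic, and $\int\partial_1v_0^1=2m_0\kappa^2\ge\kappa^2$. So (5.7) and (5.8) give (L2), (L3) and (L4).

### 5.4 Regularity and mollification

Fix $\kappa$ and let $n\to\infty$. From the choice of parameters,
$$\log\#\mathcal Q_n=O(n\log n),\qquad\log\frac{r_{n-1}}{r_n}=O(\log^2n),\qquad\log\frac1{r_n}\ge\sum_{l\le n}\Lambda_l\ge C^{-1}n\log^2n.$$
Hence $\#\mathcal Q_n$, $r_{n-1}/r_n$ and $m_n/\epsilon_n$ are all $r_n^{-o(1)}$. It follows that $K=\bigcap K_n$ has Hausdorff dimension zero, and that $|K_{n-1}|\le r_n^{2-o(1)}$. By (5.6),
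$$\|G_n\|_{W^{1,p}}^p\le r_n^{2-p-o(1)}.$$
So $\psi_n$ converges in $W^{1,p}(\mathbb T^2)$ for every $p<2$. The limit $\psi$ equals $\psi_n$ outside $K_n$, and is therefore smooth outside $K$.

By Sobolev embedding in the plane, $\psi\in B^s_{p,1}$ whenever $0\le s<1$, $2\le p<\infty$ and $sp<2$. With $s=1-\gamma$, this is the stated Besov regularity of $b$. Adding further periodic variables does not change it. For $\beta<1$,
$$\int e^{|\psi|^\beta}\le e^{m_0^\beta}+\sum_{n\ge1}e^{(Cm_n)^\beta}|K_{n-1}|<\infty.$$

It remains to check (L1). The function $G_l$ is bounded by $Cm_l$ and has mean zero on each tile of side $\rho_l$. Subtracting a constant from $\phi_N$ on each tile gives
$$\|G_l*\phi_N\|_\infty\le C_\phi\,m_l\rho_lN.$$
The sequence $m_l\rho_l$ decreases at least geometrically. Take $N_n=\lceil nm_n/(\epsilon_nr_n)\rceil$. By (5.6),
$$\begin{aligned}
\|\psi*\phi_{N_n}-\psi_n\|_\infty&\le C_\phi\Big(\frac{\|\nabla\psi_n\|_\infty}{N_n}+N_nm_{n+1}\rho_{n+1}\Big)\\
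&\le C_\phi\Big(\frac1n+\frac{n\,m_nm_{n+1}}{\epsilon_nk_{n+1}}\Big).
\end{aligned}$$
This tends to zero because $\epsilon_nk_{n+1}\ge n^4$. So $\psi$ has a $\kappa$-ladder. The regularity properties above are unchanged when $\psi$ is multiplied by $\kappa^{-3}$, and Lemma 7 proves Theorem 3. ∎

## 6. Consequences and sharpness

**Proof of Corollary 4.** We use only that there are two different limit diffusions. Call their defining subsequences the first and the second. Let $P_t,P'_t$ be their semigroups on $\mathbb T^2$, and $R\ne R'$ their resolvents at $\lambda=1$.

For part 1, choose a smooth $f$ with $P_tf\ne P'_tf$ for some $t$. Along each subsequence the solutions of the mollified equation converge locally uniformly, and their gradients are bounded in $L^2_{t,x}$. Since $\psi^N\to\psi$ in $L^2$, both limits solve the equation.

For part 2, let $T_N=(-L_N)^{-1}:H^{-1}(\Omega)\to H_0^1(\Omega)$. These operators are uniformly bounded. After refining the two subsequences, they converge in the weak operator topology to $T$ and $T'$. Both $Tg$ and $T'g$ are approximation solutions. Since $C_c^\infty(\Omega)$ is dense in $H^{-1}(\Omega)$, it suffices to show that $T\ne T'$.

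Fix smooth periodic $f,f'$. On the torus, let $U_N=(1-L_N)^{-1}f$ and $Z_N=(1-L_N^*)^{-1}f'$. Weakly in $H^1$, we have $U_N\to U=Rf$ along the first subsequence, and $Z_N\to Z=(R')^*f'$ along the second.

Choose $\zeta\in C_c^\infty((-1,1)^2)$ whose integer translates sum to $1$. Choose $\zeta'\in C_c^\infty(\Omega)$ equal to $1$ near $\operatorname{supp}\zeta$. Then
$$L_N(\zeta U_N)=\zeta(U_N-f)+2\nabla\zeta\cdot\nabla U_N+U_N\Delta\zeta-\psi^N\nabla U_N\wedge\nabla\zeta+\nabla(\psi^NU_N)\wedge\nabla\zeta.$$
Along the first subsequence, $\psi^NU_N$ converges strongly in $L^2$. The first four terms converge weakly in $L^{3/2}(\Omega)$, which embeds compactly in $H^{-1}(\Omega)$. So $-L_N(\zeta U_N)$ converges strongly in $H^{-1}(\Omega)$ to some $g$, and $Tg=\zeta U$. The distribution $g$ is supported in $\operatorname{supp}\zeta$, and its integer translates sum to $f-U$.

In the same way, along the second subsequence $-L_N^*(\zeta'Z_N)\to g'$ strongly. Here $(T')^*g'=\zeta'Z$, and $g'=f'-Z$ near $\operatorname{supp}\zeta$. If $T=T'$, then
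$$\int_{\mathbb T^2}(f'-Z)U=\langle g',\zeta U\rangle=\langle g,\zeta'Z\rangle=\int_{\mathbb T^2}(f-U)Z.$$
Hence $\int f'Rf=\int f'R'f$ for all $f,f'$, contradicting $R\ne R'$. ∎

**Sharpness within the same class of solutions.** Suppose that $e^{c|\psi|}\in L^1(\mathbb T^2)$ for some $c>0$. By Surnachev's theorem [Su], the Dirichlet problem on a disc has a unique solution. By the proof just given, there is then exactly one limit diffusion. So the whole mollified sequence converges, from every initial law, to a limit that does not depend on the mollifier.

By the John–Nirenberg inequality, this applies when $b\in L^2$, since $H^1(\mathbb T^2)\subset\mathrm{BMO}$. It also applies when $b\in C^{-1}_w$ with $\sum w_j^{-2}<\infty$, since then $\psi\in B^0_{\infty,2}\subset\mathrm{BMO}$. Thus **$C^{-1}_w$ contains an indeterminate drift if and only if $\sum w_j^{-2}=\infty$, and $L^p$ contains one if and only if $p<2$.**

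The two examples cannot be merged. If $b\in C^{-1}\cap L^1$, interpolation gives $\|\Delta_j\psi\|_r\lesssim2^{-j/r}$. Hence $\|\psi\|_r=O(r)$, and $\psi$ is exponentially integrable.

**Compactly supported drifts.** Fix an indeterminate drift, an initial law $\mu$ and $T>0$. By Proposition 1(f), two of its limit diffusions give different expectations to some bounded continuous functional on $C([0,T];\mathbb R^d)$. We may choose the functional to vanish on paths that leave a large ball $B_R$.

Replace $\psi$ in (1.2) by $\zeta\psi$, where $\zeta\in C_c^\infty(\mathbb R^d)$ equals $1$ on $B_{R+1}$. The new drift is divergence-free and lies in $H^{-1}_p(\mathbb R^d)$ for all $2\le p<\infty$, so it satisfies the hypothesis of the existence theorem in [HZ]. For large $N$ its mollifications agree with $b_N$ on $B_R$, so the laws of the mollified equations still do not converge. The passage to a subsequence in that theorem is therefore unavoidable, and the solutions it produces are not unique.
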